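\documentclass[10pt]{amsart}

\usepackage{amsmath, amsfonts, amssymb, amsthm, mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand\A{\mathbb{A}_k}
\newcommand\F{\mathscr{F}}
\newcommand\W{\mathscr{W}}
\newcommand\D{\mathscr{D}}
\newcommand\E{\mathscr{E}}
\newcommand\oX{\overline{X}}
\newcommand\RG{{\rm R}\Gamma}

\begin{document}

\title[Nilpotent decomposition and converse theorem]{On the nilpotent decomposition \\ and the converse theorem for reductive groups \\ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bf G$ be a connected reductive group over a global function field of any characteristic. We decompose the complex of constant terms of $\bf G$, in every cohomological degree, into generalized Whittaker spaces. In very good characteristic there is one term for each rational nilpotent orbit; it is twisted by the Steinberg module of the centralizer and placed in degree equal to the rank of the centralizer. Degrees zero and one give a converse theorem: prescribed constant terms and anisotropic Fourier coefficients come from an automorphic function exactly when they satisfy one functional equation for each orbit of rank one. For sufficiently small representations, no functional equation is needed.
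\end{abstract}

\maketitle

\section*{introduction}

A converse theorem turns functional equations into automorphic forms. It is the step that leads from the rationality and holomorphy of Langlands-Shahidi $L$-functions to functoriality for the classical groups in Lomel\'i's article \cite{Lom}. The theorems available for this purpose \cite{Weil, JL, JPSS, CPS1, CPS2} are about ${\rm GL}_n$, because they start from the Whittaker expansion of Piatetski-Shapiro and Shalika \cite{PS, Sha}. Related results exist for holomorphic Siegel modular forms \cite{Imai, BR}, and the hypotheses for ${\rm GL}_2$ continue to be weakened \cite{AK, BLZ}. For an arbitrary group one would like to know which Fourier coefficients should be prescribed, which equations they must satisfy, and how these equations are related to each other. We answer the three questions over function fields.

The answers are the lowest degrees of one statement, the nilpotent decomposition (Theorem~\ref{main}). Constant terms along standard parabolic subgroups form a complex, whose cohomology in degree zero is the space of cuspidal functions. We show that this complex is built from spaces of Fourier coefficients, each twisted by the homology of a convex subset of a spherical building. The group need not be quasi-split, and no characteristic is excluded. In very good characteristic, a nilpotent orbit whose centralizer has rank $\ell$ contributes in degree $\ell$ only (Corollary~\ref{steinberg}). The result may be compared with Springer's theorem that the Steinberg function of a finite Lie algebra is the Fourier transform of the nilpotent cone \cite{Spr}.

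The closest earlier work concerns the first question, over number fields. Following Miller and Sahi \cite{MS} and Gomez, Gourevitch and Sahi \cite{GGS}, it was proved by Gourevitch, Gustafsson, Kleinschmidt, Persson and Sahi that an automorphic form is determined by its Levi-distinguished coefficients \cite{GGKPS}. The uniqueness part of our converse theorem is a counterpart of their result. We also take from \cite{GGS} the idea of deforming the semisimple element in the degenerate Whittaker models of M{\oe}glin and Waldspurger \cite{MW}.

In \S~\ref{sheaf} we assemble all of these deformations into one sheaf on the Weyl chamber, in the spirit of the sheaves of Schneider and Stuhler on the Bruhat-Tits building \cite{SS}. In \S~\ref{morse} we compute its cohomology by Morse theory for the Euclidean norm. The critical points turn out to be the optimal cocharacters of Kempf and Hesselink \cite{Kem, Hes}. The argument uses convexity in place of $\mathfrak{sl}_2$-triples and root exchange, which is why small characteristics cause no difficulty.

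We deduce the converse theorem in \S~\ref{converse} (Theorem~\ref{conv}). It requires no growth condition and is not restricted to cusp forms. Orbits of rank zero carry the data, and orbits of rank one carry the functional equations. Orbits of higher rank impose nothing, because a building of rank at least two is connected.

The translation into nilpotent orbits is made in \S~\ref{orbits}. For example, automorphy on $G_2$ amounts to two functional equations when the characteristic exceeds $3$. In \S~\ref{small} we prove that a representation with no Fourier coefficient of rank at most one has exactly as many automorphic realizations as it has compatible systems of constant terms (Theorem~\ref{automatic}).

We do not obtain a new case of functoriality. Our functional equations are identities between series of Fourier coefficients, and these series need not be Euler products. For ${\rm GL}_n$ their number is $\lfloor n/2 \rfloor$, as in the conjecture of Jacquet recorded in \cite{CPS2}, but we do not identify them with Rankin-Selberg functional equations.

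\section{Fourier coefficients over function fields}\label{fourier}

\subsection{Notation} Throughout, $k$ is a global function field of characteristic $p$, with ad\`eles $\A$, and $\psi$ is a non-trivial character of $k \backslash \A$. Let $\bf G$ be a connected reductive group over $k$. Choose a minimal parabolic subgroup ${\bf P}_0$ and, inside it, a maximal split torus ${\bf A}_0$ of the derived group. Write $\Delta$ for the simple roots and $\mathfrak{a} = X_*({\bf A}_0) \otimes \mathbb{R}$. We give $\mathfrak{a}$ the inner product $\langle u,v \rangle = \sum \alpha(u)\alpha(v)$, the roots being counted with multiplicity.

Fix a compact open subgroup $\mathcal{K}$ of ${\bf G}(\A)$. A \emph{function} is a complex valued function on ${\bf G}(\A)/\mathcal{K}$, and it is \emph{automorphic} if it is left invariant under ${\bf G}(k)$. Our constructions commute with right translations and with shrinking $\mathcal{K}$. In the limit over $\mathcal{K}$, they give smooth representations of ${\bf G}(\A)$. For a split unipotent group $\bf N$, the compact quotient $[{\bf N}] = {\bf N}(k) \backslash {\bf N}(\A)$ is given volume one.

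\subsection{Constant terms} For $I \subset \Delta$, let ${\bf P}_I$ be the standard parabolic subgroup whose Levi component has simple roots $\Delta - I$, and let ${\bf U}_I$ be its unipotent radical. Let $\mathscr{A}_I$ be the space of functions that are left invariant under ${\bf P}_I(k){\bf U}_I(\A)$. For $I \subset J$, integration over $[{\bf U}_J]$ maps $\mathscr{A}_I$ to $\mathscr{A}_J$. With alternating signs, these maps form the \emph{complex of constant terms}
\begin{equation*}
   \mathscr{C}: \quad \mathscr{A}_\emptyset \rightarrow \bigoplus_{|I|=1} \mathscr{A}_I \rightarrow \bigoplus_{|I|=2} \mathscr{A}_I \rightarrow \cdots \rightarrow \mathscr{A}_\Delta.
\end{equation*}
It starts in degree zero, so $H^0(\mathscr{C})$ is the space of cuspidal automorphic functions.

\subsection{Generalized Whittaker spaces} Let $X \subset \mathfrak{a}$ be the closed dominant chamber. For $x \in X$, let ${\bf P}_x = {\bf M}_x {\bf U}_x$ be the standard parabolic subgroup whose roots satisfy $\alpha(x) \geq 0$. Let
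\begin{equation*}
   {\bf N}_x^+ \subset {\bf N}_x \subset {\bf U}_x
\end{equation*}
be the split unipotent subgroups whose roots satisfy $\alpha(x) > 1$ and $\alpha(x) \geq 1$, respectively. Both are normal in ${\bf P}_x$. Put ${\bf V}_x = {\bf N}_x/{\bf N}_x^+$.

Over a separable closure, the root coordinates make ${\bf V}_x$ a vector space, and this structure descends to $k$. By Chevalley's commutator formula, ${\bf U}_x$ acts trivially on ${\bf V}_x$ and ${\bf M}_x$ acts linearly: the terms of degree at least two in a coordinate of ${\bf V}_x$ lie in ${\bf N}_x^+$. Write $V_x^*$ for the dual of the $k$-vector space ${\bf V}_x(k)$.

A \emph{pair} $(x,\xi)$ consists of $x \in X$ and $\xi \in V_x^*$. Its \emph{norm} is $\|x\|$. We let ${\rm supp}(\xi)$ be the set of roots on whose weight spaces $\xi$ is non-zero, and $C_\xi$ the stabilizer of $\xi$ in ${\bf M}_x(k)$. The pair defines a character $\psi_\xi = \psi \circ \xi$ of ${\bf N}_x(\A)$. Let $\W_{x,\xi}$ be the space of functions such that
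\begin{equation*}
   f(ung) = \psi_\xi(n) f(g), \quad u \in {\bf U}_x(k), \ n \in {\bf N}_x(\A).
\end{equation*}
An element $\gamma \in {\bf M}_x(k)$ maps $\W_{x,\xi}$ to $\W_{x,\gamma\xi}$ by $(\gamma f)(g) = f(\gamma^{-1}g)$. For a left ${\bf U}_x(k)$-invariant function $f$, we have the Fourier coefficient
\begin{equation*}
   E_{x,\xi}f(g) = \int_{[{\bf N}_x]} f(ng) \overline{\psi}_\xi(n) \, dn,
\end{equation*}
which belongs to $\W_{x,\xi}$.

\begin{lemma}\label{series}
The map $f \mapsto (E_{x,\xi}f)_\xi$ is an ${\bf M}_x(k)$-equivariant bijection from the left ${\bf U}_x(k){\bf N}_x^+(\A)$-invariant functions onto $\prod_{\xi \in V_x^*} \W_{x,\xi}$.
\end{lemma}
\begin{proof}
An element of $\W_{x,\xi}$ vanishes at $g$ unless $\psi_\xi$ is trivial on ${\bf N}_x(\A) \cap g\mathcal{K}g^{-1}$. This group has open image in the compact group $[{\bf V}_x]$, so only finitely many $\xi$ qualify. Hence every family in the product can be summed. By Fourier inversion on $[{\bf V}_x]$, summation is the inverse map.
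\end{proof}

\subsection{Directions}\label{directions} We use the spherical building $\mathscr{B}_x$ of ${\bf M}_x$ whose standard apartment is the unit sphere of $\mathfrak{a}$; see \cite{CLT}. For a unit vector $v$, let ${\bf Q}_v$ be the parabolic subgroup of ${\bf M}_x$ whose roots satisfy $\alpha(v) \geq 0$. Let $S_x$ be the set of unit vectors that are dominant for ${\bf M}_x$. The points of $\mathscr{B}_x$ are the $d = \gamma v$, with $v \in S_x$ and $\gamma \in {\bf M}_x(k)/{\bf Q}_v(k)$. We put ${\bf Q}_d = \gamma {\bf Q}_v \gamma^{-1}$, and call the translates of $S_x$ chambers.

We need two standard properties. First, any two chambers lie in a common apartment; there, two points that are not opposite are joined by a shortest arc, which does not depend on the apartment. Second, the points opposite to $d$ form one orbit under the $k$-points of the unipotent radical of ${\bf Q}_d$.

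Let $V_v^*$ be the space of $\xi \in V_x^*$ such that $\alpha(v) \leq 0$ for all $\alpha \in {\rm supp}(\xi)$. This is the part of $V_x^*$ of non-negative $v$-weight, so it is stable under ${\bf Q}_v(k)$. For $d = \gamma v$ we may therefore set $V_d^* = \gamma V_v^*$ and $\langle d,x \rangle = \langle v,x \rangle$. The \emph{space of directions} of a pair is
\begin{equation*}
   \D(x,\xi) = \left\{ d \in \mathscr{B}_x \ \vert \ \langle d,x \rangle \geq 0 \text{ and } \xi \in V_d^* \right\}.
\end{equation*}
It meets every apartment in the unit vectors of a convex polyhedral cone. Thus it contains the arc between any two of its points that are not opposite.

We call the pair \emph{anisotropic}, or \emph{of rank zero}, if $\D(x,\xi)$ is empty. It is \emph{of rank one} if $\D(x,\xi)$ has at least two connected components. It is \emph{critical} if $\langle d,x \rangle = 0$ for all $d \in \D(x,\xi)$.

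To fix the topology, triangulate the compact spherical polyhedron
\begin{equation*}
   H_x = \left\{ v \in S_x \ \vert \ \langle v,x \rangle \geq 0 \right\}
\end{equation*}
so that every root has constant sign, possibly zero, on every open simplex. The ${\bf M}_x(k)$-translates of these simplices form a simplicial complex, of which $\D(x,\xi)$ is a $C_\xi$-stable subcomplex.

\begin{lemma}\label{convex}
\begin{itemize}
   \item[(i)] If $(x,\xi)$ is not critical, then $\D(x,\xi)$ is contractible.
   \item[(ii)] Only finitely many $x$ occur in critical pairs.
   \item[(iii)] Let $(x,\xi)$ have rank one. Then it is critical, and the points of $\D(x,\xi)$ are pairwise opposite. The stabilizer in $C_\xi$ of any of these points permutes the others transitively.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), take $d \in \D(x,\xi)$ with $\langle d,x \rangle > 0$. A point $d'$ opposite to $d$ has $\langle d',x \rangle < 0$, so it is not in $\D(x,\xi)$. We may then contract to $d$ along arcs. The contraction is continuous, since each simplex lies in an apartment containing $d$.

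For (ii), let $v$ be the orthogonal projection of $x$ to the common kernel of the roots in ${\rm supp}(\xi)$. If $v \neq 0$, then $v/\|v\| \in \D(x,\xi)$ and $\langle v,x \rangle > 0$. For a critical pair we thus have $v=0$. Together with the equations $\alpha(x) = 1$, for $\alpha \in {\rm supp}(\xi)$, this determines $x$ from ${\rm supp}(\xi)$.

For (iii), suppose that $\D(x,\xi)$ has two distinct points that are not opposite. The arc between them contains two distinct points of one chamber. These are not conjugate under ${\bf M}_x(k)$, so no point is opposite to both. Every point of $\D(x,\xi)$ can then be joined to the arc, contrary to hypothesis. Hence the points are pairwise opposite. Since opposite points have opposite inner products with $x$, the pair is critical.

Finally, let $d,d',d''$ be three points of $\D(x,\xi)$. Choose a $k$-point $u$ of the unipotent radical of ${\bf Q}_d$ with $ud' = d''$. Both $\xi$ and $u\xi$ lie in $V_d^* \cap V_{d''}^*$. In an apartment containing $d$ and $d''$, this intersection is the space of $d$-weight zero. But $u\xi - \xi$ has only positive $d$-weights. Hence $u\xi = \xi$.
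\end{proof}

\subsection{The nilpotent decomposition} The pair $(0,0)$ is critical. Let
\begin{equation*}
   0 = r_0 < r_1 < \cdots < r_m
\end{equation*}
be the norms of the critical pairs, and put $r_{-1} = -1$. Define
\begin{equation}\label{Eij}
   \E_j^i = \prod_{(x,\xi)} {\rm Hom}_{C_\xi}\left( \widetilde{H}_{i-1}(\D(x,\xi)), \W_{x,\xi} \right).
\end{equation}
The product is over the critical pairs of norm $r_j$, with $\xi$ taken modulo ${\bf M}_x(k)$. Reduced homology has complex coefficients, and $\widetilde{H}_{-1}(\emptyset) = \mathbb{C}$. Thus only anisotropic pairs contribute for $i=0$, and only pairs of rank one contribute for $i=1$.

\begin{theorem}\label{main}
There are graded spaces $\mathscr{H}_{-1}^\bullet, \mathscr{H}_0^\bullet, \ldots, \mathscr{H}_m^\bullet$, with $\mathscr{H}_{-1}^\bullet = 0$ and $\mathscr{H}_m^\bullet = H^\bullet(\mathscr{C})$, and long exact sequences
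\begin{equation*}
   \cdots \rightarrow \mathscr{H}_{j-1}^i \rightarrow \mathscr{H}_j^i \rightarrow \E_j^i \rightarrow \mathscr{H}_{j-1}^{i+1} \rightarrow \cdots, \quad 0 \leq j \leq m.
\end{equation*}
In particular, there is a spectral sequence converging to $H^\bullet(\mathscr{C})$ whose first page, in total degree $i$, is $\bigoplus_j \E_j^i$. In the limit over $\mathcal{K}$, all maps are ${\bf G}(\A)$-equivariant.
\end{theorem}

The proof occupies the next two sections.

\section{A sheaf of partial constant terms}\label{sheaf}

We use the basic cohomology of sheaves on compact spaces, as in Chapter~II of \cite{KS}. This includes proper base change, and the fact that the cohomology of a closed subset is the limit of the cohomology of its neighborhoods.

\subsection{Definition of the sheaf} The simple roots identify $X$ with $[0,\infty)^\Delta$. Let $\oX = [0,\infty]^\Delta$ and $\partial X = \oX - X$. Every positive root extends to a continuous function from $\oX$ to $[0,\infty]$, so ${\bf P}_x$ and ${\bf N}_x^+$ are defined for all $x \in \oX$. Let $\F_x$ be the space of functions that are left invariant under ${\bf P}_x(k){\bf N}_x^+(\A)$, and put
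\begin{equation*}
   E_x f(g) = \int_{[{\bf N}_x^+]} f(ng) \, dn.
\end{equation*}

If $y$ is close to $x$, then ${\bf P}_y \subset {\bf P}_x$ and ${\bf N}_y^+ \supset {\bf N}_x^+$. Hence $E_y$ maps $\F_x$ to $\F_y$, and these maps are transitive. We obtain a sheaf $\F$ on $\oX$ with stalks $\F_x$. A section over a subset $\Omega$ is a family $(\phi_x)_{x \in \Omega}$, with $\phi_x \in \F_x$, such that
\begin{equation}\label{section}
   \phi_y = E_y \phi_x \quad \text{for all } y \in \Omega \text{ close enough to } x.
\end{equation}

\subsection{Global cohomology} For $I \subset \Delta$, let $X_I$ be the face of $\oX$ where the roots in $I$ are infinite. Let $x_I \in X_I$ be the corner where the other simple roots vanish. Then $X_\emptyset = \oX$ and $\F_{x_I} = \mathscr{A}_I$.

\begin{lemma}\label{faces}
We have $H^i(X_I,\F) = 0$ for $i > 0$. The sections over $X_I$ are the families $(E_x\phi)_{x \in X_I}$, with $\phi \in \mathscr{A}_I$.
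\end{lemma}
\begin{proof}
These families are sections, so it suffices to prove that restriction to $x_I$ is an isomorphism on cohomology. We may assume $I \neq \Delta$. The coordinates $\alpha/(1+\alpha)$ identify $X_I$ with the cube $[0,1]^{\Delta - I}$. Let $Y$ be the contractible subset where some coordinate is $1$. The map
\begin{equation*}
   c: [0,1] \times Y \rightarrow X_I, \quad c(t,y) = ty,
\end{equation*}
is proper and surjective, with contractible fibers. Hence $\F$ and $c^{-1}\F$ have the same cohomology.

Fix $y \in Y$. The group ${\bf P}_{ty}$ is independent of $t > 0$. For a positive root $\alpha$, the set of $t$ with $\alpha(ty) > 1$ is empty or of the form $(t_\alpha,1]$. Thus $(0,1]$ is a finite disjoint union of intervals $(a,b]$ on which $c^{-1}\F$ is constant. A constant sheaf on such an interval has no cohomology with compact supports. It follows that the cohomology of $[0,1] \times \{y\}$ is the stalk at $(0,y)$.

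By proper base change for the projection to $Y$, the cohomology of $[0,1] \times Y$ is that of $\{0\} \times Y$. On this contractible space the sheaf is constant, with value $\mathscr{A}_I$.
\end{proof}

Call a family $(\phi_I)_{I \neq \emptyset}$, with $\phi_I \in \mathscr{A}_I$, \emph{compatible} if $\phi_J$ is the constant term of $\phi_I$ whenever $I \subset J$.

\begin{corollary}\label{boundary}
The sections of $\F$ over $\oX$ correspond to the automorphic functions, and the sections over $\partial X$ to the compatible families. Furthermore, $H^\bullet(\oX,\partial X;\F) = H^\bullet(\mathscr{C})$.
\end{corollary}
\begin{proof}
The faces $X_{\{\alpha\}}$ form a finite closed cover of $\partial X$, whose intersections are the $X_I$ with $I \neq \emptyset$. Apply Lemma~\ref{faces} to $\oX$ and to the Mayer-Vietoris resolution of this cover.
\end{proof}

\section{Morse theory and the nilpotent decomposition}\label{morse}

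For real $r$, let $B_r = \{ x \in X \ \vert \ \|x\| \leq r \}$ and $\Omega_r = \oX - B_r$. The open sets $\Omega_r$ shrink to $\partial X$ as $r \rightarrow \infty$, and $\Omega_r = \oX$ for $r < 0$. We follow the cohomology of $\F$ along this family.

\subsection{Local cohomology} Fix $x \in X$, put $r = \|x\|$, and let $\iota$ be the inclusion of $\Omega_r$ in $\oX$. The stalk $L_x = (\RG_{B_r}\F)_x$ fits in a distinguished triangle
\begin{equation}\label{triangle}
   L_x \rightarrow \F_x \rightarrow ({\rm R}\iota_* \iota^{-1}\F)_x \xrightarrow{+1}.
\end{equation}

\begin{proposition}\label{local}
For every $i$, we have
\begin{equation*}
   H^i(L_x) = \prod_{\xi \in {\bf M}_x(k) \backslash V_x^*} {\rm Hom}_{C_\xi}\left( \widetilde{H}_{i-1}(\D(x,\xi)), \W_{x,\xi} \right).
\end{equation*}
In particular, $L_x = 0$ unless $x$ occurs in a critical pair.
\end{proposition}
\begin{proof}
For small $\delta$, the punctured $\delta$-neighborhood of $x$ in $X$ consists of the points $y = x + \rho v$, with $v \in S_x$ and $0 < \rho < \delta$. At such a point ${\bf P}_y = {\bf Q}_v {\bf U}_x$. The roots of ${\bf N}_y^+$ are those of ${\bf N}_x^+$, together with those satisfying $\alpha(x) = 1$ and $\alpha(v) > 0$. Neither group depends on $\rho$. Hence, on this neighborhood, $\F$ is the inverse image of a sheaf $\F'$ on $S_x$. By Lemma~\ref{series},
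\begin{equation}\label{stalks}
   \F_x = \Big( \prod_{\xi \in V_x^*} \W_{x,\xi} \Big)^{{\bf M}_x(k)}, \qquad
   \F'_v = \Big( \prod_{\xi \in V_v^*} \W_{x,\xi} \Big)^{{\bf Q}_v(k)},
\end{equation}
and the maps between these stalks are the coordinate projections.

The point $x + \rho v$ is in $\Omega_r$ exactly when $\rho > -2\langle v,x \rangle$. The part of the neighborhood inside $\Omega_r$ is therefore a trivial bundle of open intervals over
\begin{equation*}
   \left\{ v \in S_x \ \vert \ \langle v,x \rangle > -\delta/2 \right\}.
\end{equation*}
As $\delta \rightarrow 0$, these sets form a basis of neighborhoods of $H_x$. Thus the third term of \eqref{triangle} is $\RG(H_x,\F')$.

The sheaf $\F'$ is constant on each open simplex $\sigma$ of $H_x$. Its cohomology is computed by simplicial cochains, so $L_x$ is represented by the complex
\begin{equation}\label{cells}
   \F_x \rightarrow \bigoplus_{\dim \sigma = 0} \F'_\sigma \rightarrow \bigoplus_{\dim \sigma = 1} \F'_\sigma \rightarrow \cdots,
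\end{equation}
starting in degree zero. The stabilizer of $\sigma$ in ${\bf M}_x(k)$ is ${\bf Q}_v(k)$, for any $v \in \sigma$. By \eqref{stalks}, an element of degree $i \geq 1$ is then the same as an ${\bf M}_x(k)$-equivariant family of elements $f_{\tau,\xi} \in \W_{x,\xi}$, where $\xi \in V_x^*$ and $\tau$ is an $(i-1)$-simplex of $\D(x,\xi)$. Grouping the terms by the orbit of $\xi$, we find that \eqref{cells} is
\begin{equation}\label{chains}
   \prod_{\xi \in {\bf M}_x(k) \backslash V_x^*} {\rm Hom}_{C_\xi}\left( \widetilde{\rm Ch}_{\bullet-1}(\D(x,\xi)), \W_{x,\xi} \right),
\end{equation}
where $\widetilde{\rm Ch}$ is the augmented complex of simplicial chains.

It remains to show that $\W_{x,\xi}$ is an injective $\mathbb{C}[C_\xi]$-module. It is a product of lines, indexed by some of the double cosets ${\bf U}_x(k){\bf N}_x(\A)g\mathcal{K}$, and $C_\xi$ permutes these lines. An element that fixes the double coset of $g$ lies in the image of ${\bf P}_x(\A) \cap g\mathcal{K}g^{-1}$ in ${\bf M}_x(\A)$. This image is compact and ${\bf M}_x(k)$ is discrete, so the stabilizers are finite. Hence $\W_{x,\xi}$ is a product of modules coinduced from characters of finite subgroups, and such modules are injective.

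The last assertion follows from Lemma~\ref{convex}(i).
\end{proof}

\subsection{Crossing the critical spheres} We recall the non-characteristic deformation lemma, Proposition~2.7.2 of \cite{KS}, in the case that we need.

\begin{theorem}[Kashiwara-Schapira]\label{deform}
Let $a < b \leq \infty$. Suppose that $(\RG_{B_r}\F)_x = 0$ whenever $\|x\| = r$ and $a < r < b$. Then the restriction $\RG(\Omega_a,\F) \rightarrow \RG(\Omega_r,\F)$ is an isomorphism for $a < r < b$.
\end{theorem}

\begin{proposition}\label{crossing}
Restriction from $\Omega_{r_m}$ to $\partial X$ is an isomorphism on cohomology. For $0 \leq j \leq m$, there is a distinguished triangle
\begin{equation}\label{step}
   \bigoplus_{\|x\| = r_j} L_x \rightarrow \RG(\Omega_{r_{j-1}},\F) \rightarrow \RG(\Omega_{r_j},\F) \xrightarrow{+1},
\end{equation}
compatible with \eqref{triangle} under passage to germs. Its first term has cohomology $\E_j^\bullet$.
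\end{proposition}
\begin{proof}
By Proposition~\ref{local}, Theorem~\ref{deform} applies to the interval $(r_m,\infty)$. Letting $r \rightarrow \infty$ proves the first assertion.

The theorem also applies to $(r_{j-1},r_j)$. Letting $r \rightarrow r_j$, we see that $\Omega_{r_{j-1}}$ has the same cohomology as the compact set
\begin{equation*}
   Z = \Omega_{r_j} \cup \left\{ x \in X \ \vert \ \|x\| = r_j \right\}.
\end{equation*}
Now take the cohomology over $Z$ of the triangle $\RG_{B_{r_j}}\F \rightarrow \F \rightarrow {\rm R}\iota_*\iota^{-1}\F$. The third term is supported on $Z$, so it gives $\RG(\Omega_{r_j},\F)$. By Proposition~\ref{local} and Lemma~\ref{convex}(ii), the restriction of the first term to $Z$ is supported at finitely many points of norm $r_j$. It therefore gives the sum of the $L_x$. By Lemma~\ref{convex}(i), only critical pairs contribute to this sum.
\end{proof}

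\begin{proof}[Proof of Theorem~\ref{main}]
Put $\mathscr{H}_j^i = H^i(\oX,\Omega_{r_j};\F)$. This vanishes for $j=-1$. For $j=m$ it equals $H^i(\mathscr{C})$, by Proposition~\ref{crossing} and Corollary~\ref{boundary}. The triangle \eqref{step} gives $H^i(\Omega_{r_{j-1}},\Omega_{r_j};\F) = \E_j^i$. The required sequences are those of the triples $(\oX,\Omega_{r_{j-1}},\Omega_{r_j})$. All maps were defined by operations on the left, so they commute with right translations.
\end{proof}

\section{On the converse theorem for reductive groups}\label{converse}

\subsection{Fourier data} A \emph{Fourier datum} consists of:
\begin{itemize}
   \item[(a)] a compatible family of constant terms $(\phi_I)_{I \neq \emptyset}$;
   \item[(b)] a function $a_{x,\xi} \in \W_{x,\xi}$ for each anisotropic pair, such that $a_{x,\gamma\xi} = \gamma a_{x,\xi}$ for $\gamma \in {\bf M}_x(k)$.
\end{itemize}
The datum of an automorphic function $\phi$ is formed by its constant terms and its coefficients $E_{x,\xi}\phi$.

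A \emph{solution} of a datum on $\Omega_r$ is a section $(\phi_y)$ of $\F$ over $\Omega_r$ such that $\phi_{x_I} = \phi_I$ for $I \neq \emptyset$, and $E_{x,\xi}\phi_x = a_{x,\xi}$ for all anisotropic pairs of norm greater than $r$. By Corollary~\ref{boundary}, a solution on $\oX$ is an automorphic function with the given datum.

Suppose that we have a solution on $\Omega_{\|x\|}$. For $d = \gamma v \in \D(x,\xi)$, with $v \in H_x$, define
\begin{equation}\label{Zd}
   Z_{x,\xi}^d(g) = \int_{[{\bf N}_x]} \phi_{x + \rho v}(\gamma^{-1}ng) \overline{\psi}_\xi(n) \, dn,
\end{equation}
where $\rho > 0$ is small. This depends neither on $\rho$ nor on the choice of $\gamma$. For a pair of rank one, choose two distinct points $d^+, d^-$ of $\D(x,\xi)$. The \emph{functional equation} of the pair is
\begin{equation}\label{FE}
   Z_{x,\xi}^{d^+} = Z_{x,\xi}^{d^-}.
\end{equation}
In \S~\ref{unfolding} we write both sides in terms of the datum alone.

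\begin{theorem}\label{conv}
Fix a Fourier datum.
\begin{itemize}
   \item[(i)] It has a unique solution on $\Omega_{r_m}$.
   \item[(ii)] A solution on $\Omega_{r_j}$ extends to a solution on $\Omega_{r_{j-1}}$ if and only if \eqref{FE} holds for one pair in each conjugacy class of pairs of rank one and norm $r_j$. The extension is unique.
\end{itemize}
Consequently, automorphic functions are in bijection with the Fourier data that satisfy the functional equations of rank one, imposed in order of decreasing norm. The cuspidal functions correspond to those data with all $\phi_I = 0$.
\end{theorem}
\begin{proof}
No anisotropic pair has norm greater than $r_m$. Hence (i) follows from Corollary~\ref{boundary} and Proposition~\ref{crossing}. For (ii), the triangle \eqref{step} gives an exact sequence
\begin{equation*}
   0 \rightarrow \E_j^0 \rightarrow \F(\Omega_{r_{j-1}}) \rightarrow \F(\Omega_{r_j}) \rightarrow \E_j^1.
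\end{equation*}
In terms of the complex \eqref{chains}, the last map sends a section to the classes of the cocycles $d \mapsto Z_{x,\xi}^d$. Each of these is a locally constant $C_\xi$-equivariant function on $\D(x,\xi)$, and its class vanishes exactly when it is constant.

Constancy is automatic unless the pair has rank one. In that case it implies \eqref{FE}. Conversely, assume \eqref{FE} and let $d \neq d^+$. By Lemma~\ref{convex}(iii), some $u \in C_\xi$ fixes $d^+$ and takes $d^-$ to $d$. Then
\begin{equation*}
   Z_{x,\xi}^d = uZ_{x,\xi}^{d^-} = uZ_{x,\xi}^{d^+} = Z_{x,\xi}^{d^+}.
\end{equation*}
Thus the section extends exactly when the functional equations hold.

The extensions then form a coset of $\E_j^0 = \prod \W_{x,\xi}^{C_\xi}$, the product being over the classes of anisotropic pairs of norm $r_j$. By \eqref{stalks}, adding an element of $\E_j^0$ to a section adds its components to the coefficients $E_{x,\xi}\phi_x$. So there is exactly one extension with the prescribed coefficients. Descending induction on $j$ gives the final assertions.
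\end{proof}

\subsection{The Fourier expansion}\label{unfolding} Let $\mathcal{V}$ be the finite set of vertices in $X$ of the arrangement of hyperplanes $\alpha = 0$ and $\alpha = 1$. It contains the origin.

\begin{proposition}\label{unfold}
Let $v \in H_x \cap \D(x,\xi)$. There is a point $y$, either in $\mathcal{V}$ with $\|y\| > \|x\|$ or in $\partial X$, such that
\begin{equation*}
   Z_{x,\xi}^v = E_{x,\xi}\phi_y
\end{equation*}
for every section over $\Omega_{\|x\|}$.
\end{proposition}
\begin{proof}
Let $R$ be the set of $y \in \oX$ such that $\alpha(y) \leq 1$ for every positive root with $\alpha(x) < 1$ or $\alpha \in {\rm supp}(\xi)$. For $y \in R$, the group ${\bf N}_y^+$ is normal in ${\bf N}_x$, and $\psi_\xi$ is trivial on its adelic points. Hence $E_{x,\xi}E_y = E_{x,\xi}$. By \eqref{section}, the map $y \mapsto E_{x,\xi}\phi_y$ is locally constant on $R \cap \Omega_{\|x\|}$.

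The point $x + \rho v$ lies in the convex polyhedron $R \cap X$. If it is not a vertex, we move from it along a line in its smallest face, in a direction in which the norm increases. Either we tend to a point of $R \cap \partial X$, or we reach a face of lower dimension. Repeating this, we obtain a path in $R \cap \Omega_{\|x\|}$ ending in $\partial X$ or at a vertex.
\end{proof}

This makes the theorem explicit. For a solution defined at $y \in \mathcal{V}$, choose $d(\eta) \in \D(y,\eta)$ whenever this space is non-empty. Lemma~\ref{series} and \eqref{section} give
\begin{equation}\label{expansion}
   \phi_y = \sum_{\D(y,\eta) = \emptyset} a_{y,\eta} + \sum_{\D(y,\eta) \neq \emptyset} Z_{y,\eta}^{d(\eta)}.
\end{equation}
After a translation by ${\bf M}_y(k)$, Proposition~\ref{unfold} expresses each term of the second sum through a vertex of larger norm, or through a constant term. The recursion stops after at most $|\mathcal{V}|$ steps. It writes both sides of \eqref{FE} as iterated sums and compact integrals of the datum. For $y=0$, it is the Fourier expansion of the automorphic function itself.

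\begin{corollary}\label{rational}
Fix $g \in {\bf G}(\A)$. For automorphic $\phi$, the value $\phi(g)$ is a finite linear combination of values of its Fourier datum. The combination is independent of $\phi$ and has coefficients in $\mathbb{Z}[1/p,e^{2\pi i/p}]$. In particular, a family of automorphic functions is pointwise polynomial, or rational, in a parameter as soon as its Fourier datum is.
\end{corollary}
\begin{proof}
At a given point, each sum in the recursion runs over a finite set that depends only on the point and on $\mathcal{K}$. Each integral is a finite sum, whose weights are $p$-th roots of unity times elements of $\mathbb{Z}[1/p]$.
\end{proof}

\subsection{Two examples} Take all constant terms to be zero. For ${\rm PGL}_2$, a datum is a Whittaker function $W$. The only pair of rank one is $(0,0)$, with $\D(0,0) = \mathbb{P}^1(k)$. If $w$ is the non-trivial Weyl element, \eqref{FE} reads
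\begin{equation*}
   \sum_{a \in k^\times} W({\rm diag}(a,1)g) = \sum_{a \in k^\times} W({\rm diag}(a,1)wg).
\end{equation*}
Its Mellin transforms are the functional equations of \cite{Weil, JL}.

For ${\rm PGL}_3$, a datum is again a Whittaker function, placed at the point $(1,1)$ of $X$. The pairs of rank one lie at $(1/2,1/2)$, and their two directions lead to the vertices $(1,0)$ and $(0,1)$. There, \eqref{expansion} gives the Piatetski-Shapiro--Shalika series for the two maximal parabolic subgroups. Equation~\eqref{FE} says that these series have the same $\psi$-coefficient along the highest root group.

\section{Nilpotent orbits and Steinberg modules}\label{orbits}

In this section only, $p$ is very good for $\bf G$: it is good for the absolute root system, and it does not divide $n$ if there is a factor of type $A_{n-1}$. Let ${\bf G}'$ be the derived group and $\mathfrak{g}$ its Lie algebra. A non-degenerate invariant form identifies $V_x^*$ with the subspace $\mathfrak{g}_{x=-1}$ of $\mathfrak{g}(k)$ of $x$-weight $-1$. We write $(x,f)$ for the pair attached to an element $f$ of this subspace.

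\subsection{Associated cocharacters} Let $f \in \mathfrak{g}(k)$ be nilpotent. We call a cocharacter $h$ \emph{adapted} to $f$ if its inverse is associated with $f$ in the sense of \S~5 of \cite{Jan}; in particular, $f$ has $h$-weight $-2$. We use the following facts from \cite{Jan, McN1, McN2, Pre}.
\begin{itemize}
   \item[(a)] The stabilizer in ${\bf G}'$ of the span of $f$ is smooth. Each of its maximal $k$-tori has a unique adapted cocharacter $h$. It is defined over $k$, and is orthogonal to the cocharacters of the torus that fix $f$. Any two adapted $k$-cocharacters are conjugate under the centralizer of $f$ in ${\bf G}'(k)$.
   \item[(b)] The inverse of $h$ is optimal for $f$ in the sense of Kempf.
   \item[(c)] Let $\bf M$ be the centralizer of $h$ in ${\bf G}'$, with Lie algebra $\mathfrak{m}$. Then $[\mathfrak{m},f] = \mathfrak{g}_{h=-2}$. The centralizer ${\bf C}_f$ of $f$ in $\bf M$ is smooth and reductive.
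\end{itemize}
We also use the Kirwan-Ness criterion, recalled in \cite{Pre}. It says that the inverse of $h$ is optimal for a non-zero element of $\mathfrak{g}_{h=-2}$ exactly when this element is semistable for ${\bf M}^\perp$, the subgroup of $\bf M$ generated by the cocharacters orthogonal to $h$.

Let $\ell(f)$ be the $k$-rank of ${\bf C}_f$. By the Solomon-Tits theorem \cite{CLT}, the spherical building of ${\bf C}_f^\circ$ has reduced homology only in degree $\ell(f)-1$. This homology is the Steinberg module ${\rm St}_f$.

\begin{proposition}\label{dictionary}
The map $(x,f) \mapsto f$ induces a bijection between the conjugacy classes of critical pairs and the nilpotent ${\bf G}(k)$-orbits in $\mathfrak{g}(k)$. For a critical pair, $2x$ is adapted to $f$ and $\D(x,f)$ is the spherical building of ${\bf C}_f^\circ$.
\end{proposition}
\begin{proof}
The zero orbit corresponds to $(0,0)$, so assume $f \neq 0$. Let $(x,f)$ be critical. The proof of Lemma~\ref{convex}(ii) shows that $x$ is rational. Choose a torus as in (a) containing the image of a multiple of $x$, and let $h$ be its adapted cocharacter. Then $z = x - h/2$ fixes $f$ and is orthogonal to $h$. If $z \neq 0$, it gives a point of $\D(x,f)$, and $\langle z,x \rangle = \|z\|^2 > 0$. Hence $x = h/2$.

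Conversely, let $h$ be an adapted $k$-cocharacter. After conjugation, $x = h/2$ lies in $X$. Let $d \in \D(x,f)$. Conjugating by ${\bf M}_x(k)$, we may assume that $d$ is a vector $v \in \mathfrak{a}$. For $\rho > 0$, the roots in ${\rm supp}(f)$ are at least $1$ on $x - \rho v$. By (b) we get $\|x - \rho v\| \geq \|x\|$, which forces $\langle v,x \rangle = 0$. So the pair is critical. The conjugacy statement in (a) now gives the bijection.

Keep this $v$, and let $f_0$ be the component of $f$ of $v$-weight zero. There is a cocharacter orthogonal to $x$ on which all roots have the same signs as on $v$. Thus $f_0$ lies in the closure of the ${\bf M}^\perp$-orbit of $f$, and it is semistable. By the preceding arguments, $(x,f_0)$ is critical and $h$ is adapted to $f_0$.

By (c), the map $Y \mapsto [Y,f_0]$ from $\mathfrak{m}$ to $\mathfrak{g}_{h=-2}$ is onto in each $v$-weight. Correcting one positive weight at a time, we find a $k$-point $u$ of the unipotent radical of ${\bf Q}_v$ with $uf_0 = f$. Now $v$ is a real cocharacter of a split torus fixing $f_0$, and $d = uv$. Hence $d$ comes from the building of ${\bf C}_f^\circ$.

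In the other direction, every point of that building gives a point of $\D(x,f)$, by the orthogonality in (a). The resulting map is an isometry for the angular metrics, because any two points of the source lie in one apartment. The metric and simplicial topologies give the same homology.
\end{proof}

\begin{corollary}\label{steinberg}
The first page of the spectral sequence of Theorem~\ref{main} is, in total degree $i$,
\begin{equation*}
   \prod_{\ell(f) = i} {\rm Hom}_{C_f}\left( {\rm St}_f, \W_{x,f} \right),
\end{equation*}
where $f$ runs over the nilpotent ${\bf G}(k)$-orbits. In Theorem~\ref{conv}, the prescribed coefficients are indexed by the orbits with $\ell(f) = 0$, and the functional equations by the orbits with $\ell(f) = 1$.
\end{corollary}

\subsection{Examples} For ${\rm GL}_n$, the rank $\ell(f)$ is one less than the number of Jordan blocks. The only anisotropic coefficient is the Whittaker function, and the functional equations are indexed by the partitions $(n-j,j)$, with $1 \leq j \leq n/2$.

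For $G_2$, the anisotropic orbits are the regular orbit and the subregular orbits, the latter being indexed by cubic \'etale algebras. There are two functional equations, attached to the long and the short root vectors. The only orbit of rank two is zero.

\begin{remark}
Fix a place of $k$, pass to the limit over $\mathcal{K}$, and project to the supercuspidal Bernstein components at that place. This is an exact functor. It kills $\mathscr{A}_I$ for $I \neq \emptyset$, since these representations are parabolically induced. The spectral sequence then converges to a space of cuspidal functions in degree zero, and to zero in all other degrees. In this sense the nilpotent orbits resolve that part of the cuspidal spectrum, and the orbits of rank two account for all the relations among the functional equations.
\end{remark}

\section{On the automorphy of small representations}\label{small}

We return to arbitrary characteristic, and now let $\mathscr{A}_I$ denote the union of the earlier spaces over all $\mathcal{K}$. Call a smooth representation $\Pi$ of ${\bf G}(\A)$ \emph{small} if
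\begin{equation*}
   {\rm Hom}_{{\bf N}_x(\A)}(\Pi,\psi_\xi) = 0
\end{equation*}
for every pair of rank zero or one. For $\Pi = \otimes' \Pi_v$, it suffices that the corresponding local space vanish at one place, which may depend on the pair.

\begin{theorem}\label{automatic}
Let $\Pi$ be small. Then taking constant terms is a bijection from ${\rm Hom}_{{\bf G}(\A)}(\Pi,\mathscr{A}_\emptyset)$ onto the compatible families of ${\bf G}(\A)$-maps $\Pi \rightarrow \mathscr{A}_I$, $I \neq \emptyset$.
\end{theorem}
\begin{proof}
The anisotropic coefficients of any automorphic realization of $\Pi$ vanish, since their values at $1$ are linear forms of the excluded kind. Injectivity then follows from Theorem~\ref{conv}.

Now take a compatible family of maps. To each vector of $\Pi$, attach the Fourier datum with the given constant terms and with all $a_{x,\xi} = 0$. These data have solutions on $\Omega_{r_m}$. Suppose that they all have solutions on $\Omega_{r_j}$. By uniqueness, the solution depends linearly and ${\bf G}(\A)$-equivariantly on the vector.

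For a pair of rank one and norm $r_j$, the difference of the two sides of \eqref{FE} is therefore a ${\bf G}(\A)$-map from $\Pi$ to $\W_{x,\xi}$. Its value at $1$ is a $\psi_\xi$-equivariant linear form, so the map is zero. By Theorem~\ref{conv}(ii), the solutions extend to $\Omega_{r_{j-1}}$. After $m+1$ steps they are defined on $\oX$, and they give the required map from $\Pi$ to $\mathscr{A}_\emptyset$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} S. Agarwal and M. Krishnamurthy, \emph{A converse theorem for ${\rm GL}(2)$ over global fields without root numbers}, arXiv:2611.02217.

\bibitem{BLZ} A. R. Booker, M. Lee and N. Zubrilina, \emph{Towards a twistless converse theorem}, arXiv:2611.07921.

\bibitem{BR} J. H. Bruinier and M. Westerholt-Raum, \emph{Kudla's modularity conjecture and formal Fourier-Jacobi series}, Forum Math. Pi \textbf{3} (2015).

\bibitem{CPS1} J. W. Cogdell and I. I. Piatetski-Shapiro, \emph{Converse theorems for ${\rm GL}_n$}, Publ. Math. IH\'ES \textbf{79} (1994), 157--214.

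\bibitem{CPS2} J. W. Cogdell and I. I. Piatetski-Shapiro, \emph{Converse theorems for ${\rm GL}_n$, II}, J. Reine Angew. Math. \textbf{507} (1999), 165--188.

\bibitem{CLT} C. W. Curtis, G. I. Lehrer and J. Tits, \emph{Spherical buildings and the character of the Steinberg representation}, Invent. Math. \textbf{58} (1980), 201--210.

\bibitem{GGS} R. Gomez, D. Gourevitch and S. Sahi, \emph{Whittaker supports for representations of reductive groups}, arXiv:1610.00284.

\bibitem{GGKPS} D. Gourevitch, H. P. A. Gustafsson, A. Kleinschmidt, D. Persson and S. Sahi, \emph{A reduction principle for Fourier coefficients of automorphic forms}, arXiv:1811.05966.

\bibitem{Hes} W. H. Hesselink, \emph{Uniform instability in reductive groups}, J. Reine Angew. Math. \textbf{303/304} (1978), 74--96.

\bibitem{Imai} K. Imai, \emph{Generalization of Hecke's correspondence to Siegel modular forms}, Amer. J. Math. \textbf{102} (1980), 903--936.

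\bibitem{JL} H. Jacquet and R. P. Langlands, \emph{Automorphic forms on ${\rm GL}(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem{JPSS} H. Jacquet, I. I. Piatetski-Shapiro and J. Shalika, \emph{Automorphic forms on ${\rm GL}(3)$, I and II}, Ann. of Math. \textbf{109} (1979), 169--258.

\bibitem{Jan} J. C. Jantzen, \emph{Nilpotent orbits in representation theory}, in Lie theory, Progr. Math. 228, Birkh\"auser, 2004.

\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Grundlehren Math. Wiss. 292, Springer, 1990.

\bibitem{Kem} G. R. Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978), 299--316.

\bibitem{Lom} L. A. Lomel\'i, \emph{On the rationality and holomorphy of Langlands-Shahidi $L$-functions over function fields}, arXiv:1505.06043.

\bibitem{McN1} G. J. McNinch, \emph{Nilpotent orbits over ground fields of good characteristic}, Math. Ann. \textbf{329} (2004), 49--85.

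\bibitem{McN2} G. J. McNinch, \emph{Optimal ${\rm SL}(2)$-homomorphisms}, Comment. Math. Helv. \textbf{80} (2005), 391--426.

\bibitem{MS} S. D. Miller and S. Sahi, \emph{Fourier coefficients of automorphic forms, character variety orbits, and small representations}, arXiv:1202.0210.

\bibitem{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. \textbf{196} (1987), 427--452.

\bibitem{PS} I. I. Piatetski-Shapiro, \emph{Euler subgroups}, in Lie groups and their representations, Halsted, 1975, 597--620.

\bibitem{Pre} A. Premet, \emph{Nilpotent orbits in good characteristic and the Kempf-Rousseau theory}, J. Algebra \textbf{260} (2003), 338--366.

\bibitem{SS} P. Schneider and U. Stuhler, \emph{Representation theory and sheaves on the Bruhat-Tits building}, Publ. Math. IH\'ES \textbf{85} (1997), 97--191.

\bibitem{Sha} J. A. Shalika, \emph{The multiplicity one theorem for ${\rm GL}_n$}, Ann. of Math. \textbf{100} (1974), 171--193.

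\bibitem{Spr} T. A. Springer, \emph{The Steinberg function of a finite Lie algebra}, Invent. Math. \textbf{58} (1980), 211--215.

\bibitem{Weil} A. Weil, \emph{Dirichlet series and automorphic forms}, Lecture Notes in Math. 189, Springer, 1971.

\end{thebibliography}

\end{document}
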